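\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newenvironment{remark}{\medskip\noindent{\sc Remark.}}{\hfill$\diamond$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title{$L^p$-estimates for the wave equation\\ associated to degenerate elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsection*{Abstract}

Let $L$ denote a non-negative second order operator in divergence form with smooth coefficients on a closed manifold of dimension $d$. Its principal symbol may degenerate in an arbitrary way. At a fixed small time, a solution of $(\partial_t^2+L)v=0$ loses a certain number $\alpha$ of derivatives in $L^p$, measured by powers of $1+L$. We find the best bound for $\alpha$ that is valid for all such $L$. If $d=2$ and $1<p<\infty$, every $\alpha>2|1/p-1/2|$ suffices, and the factor $2$ cannot be lowered. If $d\ge3$, there is an operator for which no $\alpha$ suffices for any $p\ne2$. In particular, on a surface the loss of a H\"ormander type operator is bounded independently of its step. In contrast, in every dimension $d\ge4$ there are H\"ormander type operators of step $r$ that lose at least $(d-3)(r-2)|1/p-1/2|$ derivatives.

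\tableofcontents

\section{Introduction}

\subsection{Context and background}

Let $M$ be a closed manifold of dimension $d$ with a smooth positive measure $\mu$, and let $A$ be a smooth field of positive semidefinite quadratic forms on $T^*M$. Put
\[
Lf:=-\operatorname{div}_\mu(A\,df),\qquad f\in C^\infty(M),
\]
and denote the Friedrichs extension in $L^2(\mu)$ again by $L$. We call such an operator \emph{degenerate elliptic}. It is of \emph{H\"ormander type} with \emph{step} at most $r$ if $L=\sum X_j^*X_j$ for smooth real vector fields whose commutators of length at most $r$ span every tangent space.

The Cauchy problem for $\partial_t^2+L$ is solved by the operators $\cos(t\sqrt L)$ and $\sin(t\sqrt L)/\sqrt L$. By \emph{wave estimates} with loss $\alpha\ge0$ we mean the inequalities
\begin{align}
\big\|\cos(t\sqrt L)\,(1+L)^{-\alpha/2}f\big\|_p&\le C\|f\|_p,\label{w1}\\
\Big\|\frac{\sin(t\sqrt L)}{\sqrt L}\,(1+L)^{(1-\alpha)/2}f\Big\|_p&\le C\|f\|_p.\label{w2}
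\end{align}
Throughout we write $\sigma(p):=|1/p-1/2|$.

\subsubsection*{Wave estimates for elliptic operators}

For the Laplacian on $\R^d$ the critical loss is $(d-1)\sigma(p)$, by the work of Miyachi \cite{miyachi} and Peral \cite{peral}. Seeger, Sogge and Stein \cite{sss} obtained the same loss for all elliptic operators on closed manifolds. So in the elliptic case the loss depends on the dimension alone.

\subsubsection*{H\"ormander type operators}

M\"uller and Stein \cite{ms} discovered that $\alpha>(d-1)\sigma(p)$ also suffices for the sub-Laplacian on the Heisenberg group, with $d$ the topological dimension. Meyer \cite{meyer} treated the Gru\v{s}in operator $-\partial_x^2-x^2\partial_u^2$, for data supported in a strip. He proposed a systematic study of non-elliptic operators and expected the same index for many operators of H\"ormander type. It has since been established on groups of Heisenberg type by M\"uller and Seeger \cite{mse}, and on M\'etivier groups by Martini and M\"uller \cite{mm}. Martini, M\"uller and Nicolussi Golo \cite{mmn} showed that no operator of H\"ormander type admits a smaller loss uniformly for small times.

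These positive results all concern operators of step two with a large symmetry group. For a general operator of H\"ormander type, the multiplier theorem in \cite{dos} gives the wave estimates for $\alpha>Q\sigma(p)$. Here $Q$ is the doubling exponent of the control metric. It is at most $dr$, and it grows linearly with the step $r$ even when $d=2$. Without the bracket condition the control metric need not be doubling, and this argument gives nothing.

\subsubsection*{Spectral multiplier theorems}

In multiplier theorems $Q$ can often be replaced by $d$. This was found by Hebisch \cite{hebisch} and by M\"uller and Stein \cite{ms94} on the Heisenberg group. For Gru\v{s}in operators see Martini and Sikora \cite{masi}, and for the Engel group see Han and Yang \cite{hy}. The result closest to our positive theorems is due to Dall'Ara and Martini \cite{dm}. They proved a sharp multiplier theorem, independent of the step, for $-\partial_x^2-V(x)\partial_u^2$ with $V$ in a class of power-like functions. Their proof uses the invariance under translations in $u$.

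This raises the question whether the topological dimension controls the loss of derivatives for \emph{every} operator, at least up to a constant factor.

\subsection{The main results}

On surfaces it does, with no assumption on the way in which $L$ degenerates.

\begin{Theorem}\label{T1}
Let $d=2$ and let $L$ be degenerate elliptic. There is $t_1>0$ such that \eqref{w1} and \eqref{w2} hold uniformly for $|t|\le t_1$ whenever
\[
1<p<\infty\quad\text{and}\quad\alpha>2\sigma(p).
\]
If $L$ is of H\"ormander type, of any step, this is also true for $p=1$ and $p=\infty$.
\end{Theorem}

The factor $2$ is optimal in this class.

\begin{Theorem}\label{T2}
On every closed surface there is a degenerate elliptic operator for which \eqref{w1} fails whenever $0<t\le1$, $1\le p\le\infty$ and $\alpha<2\sigma(p)$.
\end{Theorem}

In higher dimensions the answer is negative.

\begin{Theorem}\label{T3}
Let $M$ be a closed manifold of dimension $d$.
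\begin{itemize}
\item[(a)] If $d\ge3$, there is a sum of squares $L=\sum X_j^*X_j$ of smooth vector fields on $M$ for which \eqref{w1} fails for all $0<t\le1$, all $p\ne2$ and all $\alpha$.
\item[(b)] If $d\ge4$ and $r\ge4$, there is an operator of H\"ormander type and step $r$ on $M$ for which \eqref{w1} fails for all $0<t\le1$, all $p\neq2$ and all
\[
\alpha\le(d-3)(r-2)\,\sigma(p).
\]
\end{itemize}
\end{Theorem}

Let $\kappa(d)$ be the infimum of the numbers $\kappa$ such that every degenerate elliptic operator in dimension $d$ satisfies the wave estimates for small times, $1<p<\infty$ and $\alpha>\kappa\sigma(p)$. The three theorems say that
\[
\kappa(2)=2,\qquad\kappa(d)=\infty\quad\text{for }d\ge3.
\]
Moreover, for $d\ge4$ the largest loss among H\"ormander type operators of step $r\ge4$ lies between $(d-3)(r-2)\sigma(p)$ and $dr\sigma(p)$. Thus the general bound in terms of $Q$ has the correct order of magnitude.

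Three points are not settled here. Theorem \ref{T1} is proved only for small times. The example in Theorem \ref{T2} is not of H\"ormander type, so we do not determine the best factor for H\"ormander type operators on surfaces. And Theorem \ref{T3}(b) does not cover $d=3$.

\subsection{Organization of this paper}

Section 2 collects standard facts. In Section 3 we state the multiplier theorem behind Theorem \ref{T1}, give a second application and sketch its proof. Section 4 reduces both results to an estimate on the torus, Proposition \ref{torus}. Section 5 contains the commutator estimates that we need, and Section 6 proves the proposition. The examples for Theorems \ref{T2} and \ref{T3} are constructed in Sections 7 and 8.

\section{Preliminaries}

\subsection{Non-negative functions and wave propagation}

If $b\ge0$ is a smooth function on Euclidean space or on a torus, Glaeser's inequality \cite{glaeser} states that
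\begin{equation}\label{glaeser}
|Db|^2\le2\|D^2b\|_\infty\,b.
\end{equation}

If $L$ is elliptic, waves travel with speed at most one in the Riemannian metric dual to $A$. An even Schwartz function $m$ with $\supp\widehat m\subseteq[-t,t]$ can be written as
\begin{equation}\label{fourier}
m(\tau)=\int_{-t}^tk(r)\cos(r\tau)\,dr,\qquad k\text{ even}.
\end{equation}
Hence $m(\sqrt L)$ enlarges supports by at most $t$. The function $m(\sqrt L)f$ depends only on the coefficients of $L$ in the $t$-neighbourhood of $\supp f$.

For every degenerate elliptic $L$, smooth functions lie in the domain of all powers of $L$. Smooth solutions of $(\partial_t^2+L)v=F$ are therefore given by Duhamel's formula.

\subsection{Resolvents and fractional powers}

The semigroup $e^{-sL}$ is Markovian. So $e^{-sL}$ and $(1+sL)^{-1}$ are contractions on $L^p$ for $1\le p\le\infty$, and so is $(1+L)^{-\beta}$ for $\beta>0$. All these operators are symmetric, and a wave estimate for $p$ is equivalent to the one for the dual exponent $p'$.

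\begin{lemma}\label{semi}
\begin{itemize}
\item[(a)] For $0<\beta<1$ and $s>0$ we have $\|sL(1+sL)^{-1}(1+L)^{-\beta}\|_{p\to p}\lesssim s^\beta$.
\item[(b)] Suppose that \eqref{w1} holds for some $t$, $\alpha$ and $p\in[1,2]$. Let $f_\lambda$, $\lambda\ge1$, be smooth functions with $\|L^lf_\lambda\|_p\le C_l\lambda^{2l}\|f_\lambda\|_p$ for all $l$. Then $\|\cos(t\sqrt L)f_\lambda\|_p\lesssim\lambda^\alpha\|f_\lambda\|_p$.
\item[(c)] Let $L$ be of H\"ormander type. For each $\epsilon>0$ there is $q>1$ such that $(1+L)^{-\epsilon}$ maps $L^1$ to $L^q$. A large power of $(1+L)^{-1}$ maps $L^1$ to $L^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), write $(1+L)^{-\beta}=c_\beta\int_0^\infty r^{-\beta}(r+1+L)^{-1}dr$, and note that $sL(1+sL)^{-1}(r+1+L)^{-1}$ has norm at most $2\min\{1/r,s\}$.

Part (b) follows from the moment inequality \cite[Section 6.6]{haase},
\[
\|(1+L)^{\alpha/2}f\|_p\lesssim\|f\|_p^{1-\alpha/2l}\,\|(1+L)^lf\|_p^{\alpha/2l},\qquad 2l>\alpha .
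\]

For (c), the heat kernel estimates of \cite{jsc} give $\|e^{-sL}\|_{1\to\infty}\lesssim1+s^{-Q/2}$ for some $Q$. Interpolate with the bound on $L^1$ and integrate against $s^{\epsilon-1}e^{-s}\,ds$.
\end{proof}

\section{A multiplier theorem and a conjecture}

Theorem \ref{T1} is a consequence of the following estimate.

\begin{Theorem}\label{T4}
Let $d=2$ and let $L$ be degenerate elliptic. There is $t_0>0$ with the following property. Let $0<t\le t_0$ and $\lambda\ge1/t$, and let $m$ be an even Schwartz function with
\begin{equation}\label{hyp}
\supp\widehat m\subseteq[-t,t],\qquad|m(\tau)|\le(1+\tau^2/\lambda^2)^{-1}.
\end{equation}
Then, for $1<p<\infty$ and $\epsilon>0$,
\begin{equation}\label{mult}
\|m(\sqrt L)\|_{p\to p}\le C_{p,\epsilon}\,(\lambda t)^{2\sigma(p)+\epsilon}.
\end{equation}
\end{Theorem}

\begin{remark}
If $L$ is elliptic at one point, then \eqref{mult} transplants to the Laplacian on $\R^2$ by the method of \cite{kst}. There the exponent $2\sigma(p)$ is optimal, as Schr\"odinger propagators show. So Theorem \ref{T4} is sharp, up to $\epsilon$, for each such operator.
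\end{remark}

It also gives the Euclidean range \cite{fs}, apart from the endpoint, for strongly singular multipliers such as $e^{i\tau^{1-\delta}}\tau^{-\beta}$.

\begin{cor}\label{symbols}
Let $d=2$ and let $L$ be of H\"ormander type. Let $0<\delta\le1$, and suppose that $|m^{(l)}(\tau)|\le C_l(1+\tau)^{-\beta-l\delta}$ for all $\tau\ge0$ and all $l$. If $1\le p\le\infty$ and $\beta>2(1-\delta)\sigma(p)$, then $m(\sqrt L)$ is bounded on $L^p$.
\end{cor}

For the Gru\v{s}in operator itself, Meyer's estimate is stronger than Theorem \ref{T1}. We expect that it persists in step two, but we have no proof.

\begin{conjecture}
If $d=2$ and $L$ is of H\"ormander type and step two, the wave estimates hold for $\alpha>\sigma(p)$.
\end{conjecture}

\subsubsection*{A short sketch of the proof of Theorem \ref{T4}}

Locally the symbol of $L$ is $\xi^2+a(x,u)\eta^2$ with $a\ge0$. Consider a wave of energy $\lambda^2$ that starts at $(x',u')$ and whose frequency in $u$ has size $R$. It lives where $a\lesssim(\lambda/R)^2$, so its speed in $u$ is at most $\lambda/R$. At time $t$ it occupies a set of area $t\cdot\lambda t/R$, while its $L^2$-norm is $(\lambda R)^{1/2}$. Thus its $L^1$-norm is at most $\lambda t$, whatever $R$ and $a$ may be.

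This cancellation of $R$ also underlies the weighted Plancherel estimates in \cite{hebisch,ms94,masi,dm}. We obtain it without separation of variables, from energy estimates for the vector fields $\partial_u$ and $(u-u')\partial_u$. As in Oleinik's work on weakly hyperbolic equations \cite{oleinik}, the commutators are controlled by \eqref{glaeser}. There is no bound for $R$ in terms of $\lambda$, so we sum over $R$ by Littlewood--Paley theory in the variable $u$.

\section{Reductions}

\subsection{Reduction to Theorem \ref{T4}}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $1<p<\infty$. We may assume that $2\sigma(p)<\alpha<1$. Put $t_1:=t_0/2$ and let $|t|\le t_1$. Both operators in question have the form $w(\sqrt L)(1+L)^{-\beta}$ with $\beta=(\alpha+\nu)/2<1$, where either
\[
\nu=0,\quad w(\tau)=\cos(t\tau),\qquad\text{or}\qquad\nu=1,\quad w(\tau)=(1+\tau^2)\frac{\sin(t\tau)}\tau.
\]
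In both cases $w$ is even and of exponential type $|t|$, and $|w(\tau)|\lesssim(1+|\tau|)^\nu$.

Choose an even Schwartz function $\psi$ with $\psi(0)=1$ and $\supp\widehat\psi\subseteq[-t_0/4,t_0/4]$. Then $\psi(\tau)-\psi(2\tau)=\tau^2\varphi(\tau)$ for an even Schwartz function $\varphi$. By the Paley--Wiener theorem, $\supp\widehat\varphi\subseteq[-t_0/2,t_0/2]$. Since $1=\psi(\tau)+\sum_{j\ge1}4^{-j}\tau^2\varphi(2^{-j}\tau)$, we get
\[
w(\sqrt L)(1+L)^{-\beta}=(w\psi)(\sqrt L)(1+L)^{-\beta}+\sum_{j\ge1}m_j(\sqrt L)B_j,
\]
where
\[
m_j(\tau):=w(\tau)\varphi(2^{-j}\tau)(1+4^{-j}\tau^2),\qquad B_j:=4^{-j}L(1+4^{-j}L)^{-1}(1+L)^{-\beta}.
\]
A fixed multiple of $2^{-j\nu}m_j$ satisfies \eqref{hyp} with parameters $t_0$ and $\lambda=2^j/t_0$. The same holds for $w\psi$ with $j=0$. By Theorem \ref{T4} and Lemma \ref{semi}(a), the $j$th term has norm $\lesssim2^{j(2\sigma(p)+\epsilon-\alpha)}$. This is summable for small $\epsilon$.

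Now let $L$ be of H\"ormander type, $p=1$ and $\alpha>1$. Choose $\epsilon>0$ with $\alpha-2\epsilon>1$, and split off the factor $(1+L)^{-\epsilon}$. It maps $L^1$ to $L^q$ for some $q>1$. The remaining operator is bounded on $L^q$, and $L^q\subseteq L^1$. The case $p=\infty$ follows by duality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{symbols}]
By the last argument it suffices to consider $1<p<\infty$. The part of $m$ on a bounded interval gives an operator from $L^1$ to $L^\infty$, by Lemma \ref{semi}(c).

Let $m_\lambda$ be the even extension of a smooth dyadic piece of $m$ supported where $\tau\sim\lambda\gg1$. Put $t:=t_0\lambda^{\epsilon-\delta}$ with $0<\epsilon<\delta$. Cut off $\widehat m_\lambda$ smoothly to $[-t,t]$. Since $\widehat m_\lambda$ decays rapidly at the scale $\lambda^{-\delta}$, this changes $m_\lambda(\tau)$ by $O(\lambda^{-N}(1+|\tau|)^{-N})$ for every $N$. By Lemma \ref{semi}(c) the corresponding operator has norm $O(\lambda^{-N})$ on $L^p$. The main part is $O(\lambda^{-\beta})$ times a function satisfying \eqref{hyp}. So
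\[
\|m_\lambda(\sqrt L)\|_{p\to p}\lesssim\lambda^{-\beta+(1-\delta+\epsilon)(2\sigma(p)+\epsilon)},
\]
and we can sum over dyadic $\lambda$ if $\epsilon$ is small.
\end{proof}

\subsection{Reduction to an elliptic operator on the torus}

Let $\T:=\R/2\pi\mathbb Z$. For smooth real functions $a>0$ and $\ell$ on $\T^2$ put
\begin{equation}\label{model}
d\mu:=e^\ell\,dx\,du,\qquad Lf:=-e^{-\ell}\big(\partial_x(e^\ell\partial_xf)+\partial_u(e^\ell a\,\partial_uf)\big).
\end{equation}

\begin{prop}\label{torus}
Theorem \ref{T4} holds for the operator \eqref{model}. The number $t_0$ depends only on upper bounds for $\|a\|_{C^2}$ and $\|\ell\|_{C^3}$, and $C_{p,\epsilon}$ depends only on these bounds, $p$ and $\epsilon$.
\end{prop}

Note that no lower bound for $a$ enters.

\begin{proof}[Proof of Theorem \ref{T4}, assuming Proposition \ref{torus}]
Fix a Riemannian metric $g$ on $M$. For $0<\eps\le1$ let $L_\eps$ be the elliptic operator that belongs to $A_\eps:=A+\eps g^{-1}$. As $\eps\to0$, the quadratic forms of $L_\eps$ decrease on $H^1(M)$ to a closable form whose closure defines $L$. By the monotone convergence theorem for forms \cite{simon}, $L_\eps\to L$ in the strong resolvent sense. Hence $m(\sqrt{L_\eps})\to m(\sqrt L)$ strongly in $L^2$. By Fatou's lemma it suffices to prove \eqref{mult} for $L_\eps$, uniformly in $\eps$. All constants below are independent of $\eps$ and of $z\in M$.

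We localize as Fefferman and Phong do in \cite{fp}. The function $\rho:=(\operatorname{tr}_gA_\eps)^{1/2}$ is positive and bounded, and it is Lipschitz by \eqref{glaeser}. Around $z$ we use the coordinates $w\mapsto\exp_z(\rho(z)w)$, $|w|<c_0$. If $A_\eps$ also denotes the coefficient matrix in normal coordinates at $z$, the new coefficient matrix is
\[
\widetilde A(w)=\rho(z)^{-2}A_\eps(\rho(z)w).
\]
It is positive definite and $\operatorname{tr}\widetilde A(0)=1$. Its first derivatives at $0$ are bounded, by \eqref{glaeser} applied to the functions $A_\eps(\xi,\xi)$ with constant $\xi$. Its higher derivatives are bounded for $|w|<c_0$, because $\rho$ is bounded. So $\widetilde A$ ranges over a bounded set in $C^\infty$. After removing a constant factor, the same is true for the logarithm of the density of $\mu$.

After a rotation we have $\widetilde A_{11}(0)\ge1/2$. Let $w(x,u)$ be the projection at time $x$ of the Hamiltonian trajectory of $\frac12\widetilde A$ that starts at the point $(0,u)$ with covector $\widetilde A_{11}^{-1/2}dw_1$. The Jacobian of this map at the origin is $\widetilde A_{11}(0)^{1/2}\ge2^{-1/2}$. Hence $(x,u)$ are coordinates on a square of fixed size, with uniform $C^\infty$ bounds for the coordinate change and its inverse. They are the Fermi coordinates of the line $w_1=0$. By the Gauss lemma the symbol of $L_\eps$ becomes $\xi^2+a(x,u)\eta^2$, and $a$ is bounded in $C^\infty$.

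Let $0\le\chi\le1$ be a cut-off function that equals one on a smaller square. Replacing $a$ by $\chi a+1-\chi$ and $\ell$ by $\chi\ell$, we obtain an operator \eqref{model} on $\T^2$ which agrees with $L_\eps$ on that square.

The speed of propagation is uniformly bounded in these coordinates. Choose first $c>0$ and then $t_0$ small. If $f$ is supported in the $g$-ball $B(z,c\rho(z))$, then $m(\sqrt{L_\eps})f$ is supported in $B(z,2c\rho(z))$ and can be computed on the torus. So it satisfies the required $L^p$-bound by Proposition \ref{torus}. Since $\rho$ is Lipschitz and $c$ is small, $M$ is covered by balls $B(z_i,c\rho(z_i))$ whose doubles have bounded overlap. Decompose a general $f$ according to this cover and sum the $p$th powers.
\end{proof}

\section{Preparations}

In this section and the next, $L$ is given by \eqref{model}, and implicit constants depend on $a$ and $\ell$ only through the bounds in Proposition \ref{torus}. Since $L$ is elliptic, all functions of $L$ that we use preserve $C^\infty(\T^2)$. We write $\|\cdot\|$ for the norm of $L^2(\mu)$ and put
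\[
\nabla f:=(\partial_xf,\sqrt a\,\partial_uf),\qquad\text{so that}\quad L=\nabla^*\nabla.
\]
Let $Y:=\gamma(u)\partial_u$, where either $\gamma=1$, or $\gamma(u)=e^{i(u-u')}-1$ for some $u'\in\T$. Put $\nu:=\|\gamma'\|_\infty$, which is $0$ in the first case and $1$ in the second.

\subsection{The commutator}

\begin{lemma}\label{comm}
For $f\in C^\infty$ we have $[Y,L]f=\nabla^*F+G$ with
\[
\|F\|\lesssim\|Yf\|+\nu\|\nabla f\|+\|f\|,\qquad\|G\|\lesssim\|f\|.
\]
\end{lemma}

\begin{proof}
Put $b:=\gamma\,\partial_ua-2\gamma'a$ and $\phi:=\gamma'+\gamma\,\partial_u\ell$. A direct computation gives
\[
[Y,L]f=-e^{-\ell}\partial_u(e^\ell b\,\partial_uf)-\nabla\phi\cdot\nabla f.
\]
The first term is $\nabla^*(0,\,a^{-1/2}b\,\partial_uf)$. By \eqref{glaeser} we have $|\partial_ua|\lesssim\sqrt a$, and hence
\[
a^{-1/2}|b\,\partial_uf|\lesssim|Yf|+\nu|\nabla f|.
\]
The second term equals $\nabla^*(f\nabla\phi)-fL\phi$, and $\nabla\phi$ and $L\phi$ are bounded.
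\end{proof}

\subsection{Functions of the wave propagator}

\begin{lemma}\label{wave}
Let $0<t\le1$, and let $m$ be an even Schwartz function with $|m|\le1$ and $\supp\widehat m\subseteq[-t,t]$. Then, for $g\in C^\infty$,
\[
\|Ym(\sqrt L)g\|\lesssim E:=\|Yg\|+\|g\|+\nu t\|\nabla g\|.
\]
\end{lemma}

\begin{proof}
For $f\in C^\infty$ put $v_f(r):=Y\cos(r\sqrt L)f$. This function is even in $r$ and satisfies
\[
v_f''+Lv_f=-[Y,L]\cos(r\sqrt L)f.
\]
The operator $\sin(r\sqrt L)/\sqrt L$ has norm at most $|r|$, and its composition with $\nabla^*$ has norm at most $1$. Also $\cos(r\sqrt L)$ increases neither $\|f\|$ nor $\|\nabla f\|$. Hence Duhamel's formula and Lemma \ref{comm} give, for $|r|\le2t$,
\begin{equation}\label{duh}
\|v_f(r)-\cos(r\sqrt L)Yf\|\lesssim\int_0^{|r|}\|v_f(r')\|\,dr'+\|f\|+\nu t\|\nabla f\|.
\end{equation}
By Gronwall's lemma, $\|v_g(r)\|\lesssim E$ for $|r|\le2t$.

Now we use the transference argument of \cite{cw}. Let $f:=m(\sqrt L)g$. By \eqref{fourier} we have $v_f=k*v_g$, where the convolution is in $r$. For $|r|\le t$ it involves only the values of $v_g$ on $[-2t,2t]$. Since $|m|\le1$, Plancherel's theorem yields
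\[
\int_{-t}^t\|v_f(r)\|^2dr\le\int_{-2t}^{2t}\|v_g(r)\|^2dr\lesssim tE^2.
\]
Moreover $\|f\|\le\|g\|$ and $\|\nabla f\|\le\|\nabla g\|$. So the right-hand side of \eqref{duh} is $O(E)$ for $|r|\le t$, and we obtain
\[
\int_{-t}^t\|\cos(r\sqrt L)Yf\|^2dr\lesssim tE^2.
\]
For every real $\tau$ we have $\int_{-t}^t\cos^2(r\tau)\,dr\ge t/2$. By the spectral theorem the left-hand side is therefore at least $\frac t2\|Yf\|^2$.
\end{proof}

\subsection{The resolvent}

For $\lambda\ge1$ put
\[
S:=(1+\lambda^{-2}L)^{-1},\qquad\|f\|_+^2:=\|f\|^2+\lambda^{-2}\|\nabla f\|^2.
\]
Then $\|Sh\|_+=\sup\{|\langle h,f\rangle|;\ \|f\|_+\le1\}$. In particular
\begin{equation}\label{res}
\|Sh\|_+\le\|h\|,\qquad\|S\nabla^*F\|_+\le\lambda\|F\|.
\end{equation}
The one-dimensional inequality $\sup_x\|f(x,\cdot)\|_{L^2(\T)}^2\lesssim\|f\|^2+\|f\|\,\|\partial_xf\|$ and duality give
\begin{equation}\label{trace}
\|f\|_{L^\infty_xL^2_u}\lesssim\lambda^{1/2}\|f\|_+,\qquad\|Sh\|_+\lesssim\lambda^{1/2}\|h\|_{L^1_xL^2_u}.
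\end{equation}

\begin{lemma}\label{rescomm}
There is $\lambda_0$ such that $\|YSh\|_+\lesssim\|SYh\|_++\|Sh\|_+$ for $\lambda\ge\lambda_0$ and $h\in C^\infty$.
\end{lemma}

\begin{proof}
We have $YS=SY-\lambda^{-2}S[Y,L]S$. By Lemma \ref{comm} and \eqref{res},
\[
\|YSh\|_+\le\|SYh\|_++C\lambda^{-1}\|YSh\|+C\|Sh\|_+.
\]
For $\lambda\ge2C$ the middle term can be absorbed on the left.
\end{proof}

\section{The proof of Proposition \ref{torus}}

Put $t_0:=\min\{1,1/\lambda_0\}$, and let $t$, $\lambda$ and $m$ be as in Theorem \ref{T4}. The function $m_1(\tau):=(1+\tau^2/\lambda^2)m(\tau)$ satisfies the hypotheses of Lemma \ref{wave}, and
\[
T:=m(\sqrt L)=m_1(\sqrt L)S=Sm_1(\sqrt L).
\]
Let $1=\sum_{j\ge0}P_j$ be a Littlewood--Paley decomposition in the variable $u$. Thus $P_j$ is convolution in $u$ with an even kernel $k_j$, whose Fourier coefficients are given by a standard smooth bump function on $|\eta|\sim2^j$ (on $|\eta|\le2$ if $j=0$). Let $\widetilde P_j$ be similar operators with $\widetilde P_jP_j=P_j$.

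\subsection{Estimates for the dyadic pieces}

\begin{lemma}\label{pieces}
Let $i,j\ge0$ and put $e_{ij}:=\min\{1,2^{j-i}\}$.
\begin{itemize}
\item[(a)] $\|P_iTP_j\|_{2\to2}\lesssim e_{ij}$.
\item[(b)] For $f\in C^\infty$ we have the pointwise bound
\[
|P_iTP_jf|^2\lesssim(\lambda t)^2\min\{1,2^{i-j}\}\;\omega_{ij}*|f|^2,
\]
where $w:=\lambda t\,2^{-j}e_{ij}^{-1}$ and, for $|x|,|u|\le\pi$,
\[
\omega_{ij}(x,u):=\frac1{tw}\,\mathbf 1_{\{|x|\le2t\}}\Big(1+\frac{|u|}w\Big)^{-2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemmas \ref{rescomm} and \ref{wave} with $Y=\partial_u$, and use \eqref{res}. This gives
\begin{equation}\label{H1}
\|\partial_uTP_jf\|_+\lesssim\|\partial_um_1(\sqrt L)P_jf\|+\|f\|\lesssim2^j\|f\|.
\end{equation}
Together with $\|T\|_{2\to2}\le1$, this proves (a).

For (b), fix $(x',u')$. Let $\theta\ge0$ be a smooth function of $x$ with integral one, supported in $|x-x'|\le t$. Put
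\[
\Lambda f:=\int\theta(x)\,(P_iTP_jf)(x,u')\,dx .
\]
We bound $|\Lambda f|^2$ uniformly in $\theta$. The claim then follows by letting $\theta$ tend to the Dirac measure at $x'$. As $L$ has real coefficients, $T$ is its own transpose with respect to $\mu$. Hence
\[
\Lambda f=\int Kf\,dx\,du,\qquad K:=P_j(e^\ell\,Th),\qquad h:=e^{-\ell}\,\theta(x)\,k_i(u-u').
\]
By finite speed of propagation, $K$ is supported in $|x-x'|\le2t$. Put $N:=(\lambda2^i)^{1/2}$ and $\gamma(u):=e^{i(u-u')}-1$, where the $i$ in the exponent is the imaginary unit. We claim that
\begin{equation}\label{K}
\|K\|\lesssim Ne_{ij},\qquad\|\gamma K\|\lesssim N\lambda t\,2^{-j}.
\end{equation}

We have $\|h\|_{L^1_xL^2_u}\lesssim2^{i/2}$. So $\|Sh\|_+\lesssim N$ by \eqref{trace}, and therefore $\|Th\|\lesssim N$ and $\|K\|\lesssim N$. If $i>j$, then Bernstein's inequality in $u$, \eqref{trace} and \eqref{H1} give
\[
|\Lambda f|\lesssim2^{-i/2}\|\partial_uTP_jf\|_{L^\infty_xL^2_u}\lesssim2^{-i/2}\lambda^{1/2}2^j\|f\|=N2^{j-i}\|f\|.
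\]
This proves the first part of \eqref{K}.

For the second part let $Y=\gamma\partial_u$. Multiplication by $\gamma$ acts on Fourier coefficients as a difference operator. Hence $\|Yh\|_{L^1_xL^2_u}\lesssim2^{i/2}$ and $\|[\gamma,P_j]\|_{2\to2}\lesssim2^{-j}$. By Lemma \ref{rescomm} and \eqref{trace} we get $\|YSh\|\lesssim N$. We also know that $\|\nabla Sh\|\lesssim\lambda N$. Lemma \ref{wave}, applied to $g=Sh$, now gives
\[
\|YTh\|\lesssim N+t\lambda N\lesssim N\lambda t.
\]
Put $\psi:=e^\ell Th$. Then $\|\psi\|+\|\partial_u(\gamma\psi)\|\lesssim N\lambda t$, and so
\[
\|\gamma K\|\le\|P_j(\gamma\psi)\|+\|[\gamma,P_j]\psi\|\lesssim2^{-j}\big(\|\partial_u(\gamma\psi)\|+\|\psi\|\big)\lesssim N\lambda t\,2^{-j}.
\]
This proves \eqref{K}.

Since $|\gamma|$ is comparable to the distance $|u-u'|$ on $\T$, the two bounds in \eqref{K} combine to
\[
\big\|(1+|u-u'|/w)K\big\|\lesssim Ne_{ij}.
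\]
By the Cauchy--Schwarz inequality,
\[
|\Lambda f|^2\lesssim N^2e_{ij}^2\,tw\;(\omega_{ij}*|f|^2)(x',u').
\]
Finally, $N^2e_{ij}^2\,tw=(\lambda t)^22^{i-j}e_{ij}=(\lambda t)^2\min\{1,2^{i-j}\}$.
\end{proof}

\subsection{Summation}

By duality we may assume that $2<p<\infty$. For $l\in\mathbb Z$ consider the operator
\[
\mathcal T_l:(f_j)_j\mapsto(P_{j+l}TP_jf_j)_j,
\]
with the convention that $P_i=0$ for $i<0$. By Lemma \ref{pieces}(a), its norm on $L^2(\ell^2)$ is $\lesssim\min\{1,2^{-l}\}$.

Let $p<q<\infty$, and let $\mathcal M$ be the strong maximal operator on $\T^2$. The kernels $\omega_{ij}$ are even, and $\omega_{ij}*W\lesssim\mathcal MW$ for $W\ge0$. By Lemma \ref{pieces}(b),
\[
\int\sum_j|P_{j+l}TP_jf_j|^2\,W\lesssim(\lambda t)^2\min\{1,2^l\}\int\sum_j|f_j|^2\,\mathcal MW.
\]
Since $\mathcal M$ is bounded on $L^{(q/2)'}$, the norm of $\mathcal T_l$ on $L^q(\ell^2)$ is $\lesssim\lambda t\min\{1,2^{l/2}\}$. Interpolation gives
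\[
\|\mathcal T_l\|_{L^p(\ell^2)\to L^p(\ell^2)}\lesssim(\lambda t)^\vartheta\,2^{-c|l|},\qquad\vartheta:=\frac{1/2-1/p}{1/2-1/q},
\]
with some $c=c(p,q)>0$. The decay comes from $L^2$ when $l>0$, and from $L^q$ when $l<0$. Now
\[
Tf=\sum_l\sum_j\widetilde P_{j+l}\,(P_{j+l}TP_j)\,\widetilde P_jf.
\]
The Littlewood--Paley inequalities in the variable $u$ therefore yield
\[
\|Tf\|_p\lesssim\sum_l(\lambda t)^\vartheta2^{-c|l|}\Big\|\Big(\sum_j|\widetilde P_jf|^2\Big)^{1/2}\Big\|_p\lesssim(\lambda t)^\vartheta\|f\|_p.
\]
As $q\to\infty$, the exponent $\vartheta$ tends to $2\sigma(p)$. This completes the proof of Proposition \ref{torus}, and with it the proofs of Theorems \ref{T4} and \ref{T1}.\qed

\section{The proof of Theorem \ref{T2}}

The examples in this section and the next are sums of squares of vector fields on $\R^d$, with Lebesgue measure. All test functions are supported in $(-2,2)^d$. To place an example on $M$, identify $(-3,3)^d$ with a coordinate patch and multiply the fields by a cut-off function that equals one near $[-2,2]^d$. In the H\"ormander case we also add fields that vanish on this cube and span the tangent space outside it. By duality it suffices to consider $1\le p<2$.

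For $k\ge2$ put $u_k:=1/k$ and $\theta_k(u):=\theta(k^2(u-u_k))$, where $\theta\in C_0^\infty((-\frac15,\frac15))$ is real and equals one near $0$. These functions have disjoint supports.

\subsection{A periodic operator}

As in the counterexamples of \cite{cz,st}, we use coefficients that oscillate at the scale of the wavelength. Let
\[
H:=-\partial_x^2-(2+\cos x)\partial_u^2\qquad\text{on }\R^2.
\]
Let $E(\xi,\eta)$ be the lowest eigenvalue of $-(\partial_x+i\xi)^2+\eta^2(2+\cos x)$ on $\T$. Near $(0,0)$ it is simple, so $E$ and a normalized eigenfunction $e(x;\xi,\eta)$ depend smoothly on $(\xi,\eta)$. The function $E$ is even in $\xi$, and
\[
E(\xi,0)=\xi^2,\qquad E(0,\eta)=2\eta^2-\tfrac12\eta^4+O(\eta^6)
\]
by second order perturbation theory. Put $\omega:=\sqrt E$ and fix a small $\eta_0>0$. At the point $(0,\eta_0)$ we have
\[
\partial_\eta\omega>0,\qquad\partial_\xi^2\omega>0,\qquad\partial_\xi\partial_\eta\omega=0,\qquad\partial_\eta^2\omega<0.
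\]
So the Hessian of $\omega$ is non-degenerate there.

Choose $0\ne b\in C_0^\infty$ supported close to $(0,\eta_0)$, and put
\[
F_s(x,u):=\int e^{i(x\xi+u\eta)}\,e(x;\xi,\eta)\cos(s\,\omega(\xi,\eta))\,b(\xi,\eta)\,d\xi\,d\eta.
\]
Then $F_0$ is a Schwartz function and $F_s=\cos(s\sqrt H)F_0$. By Parseval's identity for Bloch waves, $\|F_s\|_2^2=c\int\cos^2(s\omega)|b|^2$, which tends to a positive limit as $s\to\infty$. By stationary phase, $\|F_s\|_\infty\lesssim s^{-1}$. Hence $\|F_s\|_{p'}\lesssim s^{-2\sigma(p)}$.

Let $f_k$ be $F_0$ times a standard cut-off function at the scale $\sqrt k$. Then $\|f_k-F_0\|_2\to0$, $\|f_k\|_p\sim1$ and $\|H^lf_k\|_p\le C_l$. For fixed $t>0$ and large $k$ it follows that $|\langle\cos(kt\sqrt H)f_k,F_{kt}\rangle|\gtrsim1$. By H\"older's inequality,
\begin{equation}\label{bloch}
\|\cos(kt\sqrt H)f_k\|_p\gtrsim k^{2\sigma(p)}\|f_k\|_p.
\end{equation}

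\subsection{The example}

Define
\[
L:=-\partial_x^2+X^*X,\qquad X:=\sum_{k\ge2}e^{-k}\theta_k(u)\,(2+\cos kx)^{1/2}\,\partial_u.
\]
The series converges in $C^\infty$. Put $\Theta_k(x,u):=(kx,\,ke^k(u-u_k))$. On the strip where $\theta_k=1$ we have $L(f\circ\Theta_k)=k^2(Hf)\circ\Theta_k$.

Let $0\le t\le1$. By finite speed of propagation for $H$, the function $(\cos(kt\sqrt H)f_k)\circ\Theta_k$ is supported where $|x|\le1+O(k^{-1/2})$ and $|u-u_k|\lesssim e^{-k}$. For large $k$ this set lies in the strip and in $(-2,2)^2$. So this function equals $\cos(t\sqrt L)(f_k\circ\Theta_k)$.

If \eqref{w1} holds for some $t\in(0,1]$, then Lemma \ref{semi}(b) with $\lambda=k$ and \eqref{bloch} give $k^{2\sigma(p)}\lesssim k^\alpha$. Hence $\alpha\ge2\sigma(p)$.\qed

\section{The proof of Theorem \ref{T3}}

We send a Gaussian beam (compare \cite{ralston}) along the $s$-axis through a sequence of harmonic oscillators in the transversal variable $y$. Each oscillator acts for a quarter of its period and widens the beam by a fixed power of its energy. The number of oscillators is not limited by the dimension.

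\subsection{The operators}

In case (a) we use coordinates $(s,y,u)\in\R\times\R^n\times\R$ with $n:=d-2$, and we put $N_k:=3k$. In case (b) there is one more coordinate $z\in\R$, and we put
\[
n:=d-3,\qquad q:=r-2,\qquad N_k:=3q.
\]

For each $k\ge2$ divide $(0,1/k)$ into $N_k+1$ consecutive open intervals. Choose real functions $\chi_{k,0},\dots,\chi_{k,N_k}$ of class $C_0^\infty$ in these intervals, numbered from left to right, such that $\int\chi_{k,j}^2=\kappa_k>0$ does not depend on $j$. For $i=1,\dots,n$ put
\begin{align*}
Y_i&:=\sum_k\theta_k(u)\sum_{j=0}^{N_k}\chi_{k,j}(s)\,(u-u_k)^{N_k-j}\,\partial_{y_i},\\
Z_i&:=\sum_k\theta_k(u)\sum_{j=0}^{N_k}\chi_{k,j}(s)\,(u-u_k)^j\,y_i\,\partial_u.
\end{align*}
We multiply the $k$th family by a constant so small that both series converge in $C^\infty$ on compact sets. In case (a) we take
\[
L:=L_0:=-\partial_s^2+\sum_i(Y_i^*Y_i+Z_i^*Z_i),
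\]
and in case (b) we take
\[
L:=L_0-\partial_z^2-z^{2q}\partial_u^2-z^{2q+2}\Delta_y.
\]
In case (b) the fields $\partial_s$, $\partial_z$, $z^q\partial_u$ and $z^{q+1}\partial_{y_i}$ already satisfy the bracket condition in step $q+2=r$. The step is exactly $r$ where $z=0$ and $s<0$.

Suppose that \eqref{w1} holds for some $0<t\le1$, $1\le p<2$ and $\alpha$. We shall prove that
\begin{equation}\label{goal}
\alpha\ge\tfrac13\,n(N_k+1)\,\sigma(p)\qquad\text{for every }k>4/t.
\end{equation}
This is impossible in case (a). In case (b) it gives $\alpha>(d-3)(r-2)\sigma(p)$. So \eqref{goal} proves the theorem.

Fix such a $k$, and write $N$, $\chi_j$, $\kappa$ for $N_k$, $\chi_{k,j}$, $\kappa_k$. Note that $N\ge6$. From now on constants may depend on $k$, but not on the small parameter $\eps>0$.

\subsection{The transversal motion}

With a constant $c\ge1$ to be chosen below, put
\[
\xi:=c\,\eps^{-3},\qquad\omega:=\frac{\pi\xi}{2\kappa},\qquad\zeta:=\omega\,\eps^{-N},\qquad w_j:=\eps^{N-j}\omega^{-1/2}.
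\]
If we replace $u-u_k$ by $\eps$ and $\partial_u$ by $i\zeta$, then $\sum_i(Y_i^*Y_i+Z_i^*Z_i)$ becomes
\begin{align*}
H(s)&:=\sum_j\chi_j(s)^2\big(-\eps^{2(N-j)}\Delta_y+\eps^{2j}\zeta^2|y|^2\big)\\
&\phantom{:}=\omega\sum_j\chi_j(s)^2\big(-w_j^2\Delta_y+w_j^{-2}|y|^2\big).
\end{align*}
Let $G_w(y)$ be the $L^2$-normalized multiple of $e^{-|y|^2/2w^2}$. Let $h(s,y)$ be the solution of
\begin{equation}\label{parax}
2i\xi\,\partial_sh=H(s)h,\qquad h(s,\cdot)=G_{w_0\eps^{1/2}}\quad\text{for }s\le0.
\end{equation}

On the $j$th interval the operators $H(s)$ are multiples of one harmonic oscillator. Since $\omega\kappa/2\xi=\pi/4$, the evolution across this interval is $\exp\big(-\frac{i\pi}4(-\Delta+|y'|^2)\big)$ in the variable $y'=y/w_j$. Up to a unimodular constant this is the Fourier transform in $y'$. It maps $G_{w_j\eps^{1/2}}$ to $G_{w_j\eps^{-1/2}}$, and $w_j\eps^{-1/2}=w_{j+1}\eps^{1/2}$. By induction, $h(s,\cdot)$ is a unimodular multiple of $G_{w_N\eps^{-1/2}}$ for $s\ge1/k$. Thus the width of the beam has grown by the factor
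\begin{equation}\label{ratio}
\frac{w_N\eps^{-1/2}}{w_0\eps^{1/2}}=\eps^{-N-1}.
\end{equation}

On the $j$th interval the evolution rotates the operators $y_i/w_j$ and $-iw_j\partial_{y_i}$ into each other. Therefore any product of $l$ of them, applied to $h(s,\cdot)$, has $L^2$-norm $O(\eps^{-l/2})$. Using also \eqref{parax} and $\omega\sim\xi\sim\eps^{-3}$, we get, uniformly in $s$,
\begin{equation}\label{hb}
\|\partial_sh\|_2\lesssim\eps^{-1},\qquad\|\partial_s^2h\|_2\lesssim\eps^{-2},\qquad\|\Delta_yh\|_2\lesssim\eps^{-2N-4}.
\end{equation}
Each of the two terms of $H(s)$, applied to $h$, has norm $O(\eps^{-4})$. Moreover $w_j\eps^{-1/2}\lesssim\eps$, so $h$ and its derivatives are $O(\eps^\infty)$ for $|y|\ge1/2$.

\subsection{An approximate solution}

Fix $g_0\in C_0^\infty(\R)$ with $\|g_0\|_2=1$, and put
\[
g(u):=e^{i\zeta u}\,\eps^{-3/2}\,g_0\big(\eps^{-3}(u-u_k-\eps)\big).
\]
On the support of $g$ we have $\theta_k=1$ and $u-u_k=\eps(1+O(\eps^2))$. Since $\eps^{-3}/\zeta\sim\eps^N$, we also have
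\begin{equation}\label{gb}
\|\partial_u^lg-(i\zeta)^lg\|_2\lesssim\eps^N\zeta^l,\qquad l=1,2.
\end{equation}

In case (a) put $c:=1$, $E:=0$ and $\varphi:=1$. In case (b) let $\varphi(z)$ be the normalized ground state of $-\partial_z^2+\zeta^2z^{2q}$, and let $E$ be its eigenvalue. Then $\varphi$ is a fixed Schwartz function rescaled to the width $\zeta^{-1/(q+1)}\sim\eps^3$. Because $N=3q$, we have
\[
E=e_0\,\zeta^{2/(q+1)}=e_0\,(\pi c/2\kappa)^{2/(q+1)}\,\eps^{-6}
\]
with a constant $e_0>0$. We choose $c$ so large that $E\le\xi^2$. In both cases put
\[
\tau:=(\xi^2+E)^{1/2}\sim\eps^{-3},\qquad v:=\xi/\tau\in[\tfrac12,1].
\]

Fix $b\in C_0^\infty((-1/k,0))$ with $\|b\|_2=1$. For $|t'|\le1$ define
\[
\Psi(t'):=e^{i(\xi s-\tau t')}\,b(s-vt')\,h(s,y)\,g(u)\,\varphi(z).
\]
We multiply $\Psi$ by a fixed cut-off function in $y$ and $z$ that equals one for $|y|,|z|\le1/2$ and is supported in $|y|,|z|\le1$. This causes only errors of size $O(\eps^\infty)$, which we suppress. Thus $\|\Psi(t')\|_2=1$.

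\begin{lemma}\label{approx}
For $|t'|\le1$ we have $\|(\partial_{t'}^2+L)\Psi(t')\|_2\lesssim\eps^{-2}$.
\end{lemma}

\begin{proof}
We first replace the coefficients by their model values and estimate the errors.
\begin{itemize}
\item Replacing $\sum_i(Y_i^*Y_i+Z_i^*Z_i)$ by $H(s)$ changes terms of size $O(\eps^{-4})$ by a relative amount $O(\eps^2)$. This follows from the support of $g$ and \eqref{gb}. The term in which $\partial_u$ falls on $(u-u_k)^{2j}$ has relative size $O(1/\eps\zeta)$, which is smaller still.
\item In case (b), replacing $-\partial_z^2-z^{2q}\partial_u^2$ by $E$ gives an error $O(\eps^{-6+N})$, by \eqref{gb}.
\item In case (b), the term $z^{2q+2}\Delta_y\Psi$ is $O(\eps^{6q+6}\eps^{-2N-4})=O(\eps^2)$, by \eqref{hb}.
\end{itemize}
It remains to apply $\partial_{t'}^2-\partial_s^2+H(s)+E$ to $e^{i(\xi s-\tau t')}\,b\,h$. The result is $e^{i(\xi s-\tau t')}$ times
\[
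(\xi^2+E-\tau^2)\,bh+2i(\tau v-\xi)\,b'h+b\,(H(s)h-2i\xi\partial_sh)+v^2b''h-\partial_s^2(bh).
\]
The first three terms vanish, and the last two are $O(\eps^{-2})$ by \eqref{hb}.
\end{proof}

\subsection{Conclusion}

Put $f:=\Psi(0)$ and
\[
D(t'):=\tfrac12\big(\Psi(t')+\Psi(-t')\big)-\cos(t'\sqrt L)f.
\]
The function $D$ has vanishing Cauchy data. By Duhamel's formula and Lemma \ref{approx}, $\|\sqrt L\,D(t)\|_2\lesssim\eps^{-2}$. Trivially $\|D(t)\|_2\lesssim1$. Lemma \ref{approx} also gives $\|(L-\tau^2)\Psi(t)\|_2\lesssim\tau$, and hence $\|\sqrt L\,\Psi(t)\|_2\lesssim\tau$. Therefore
\[
\tau^2\langle D(t),\Psi(t)\rangle=\langle\sqrt L\,D(t),\sqrt L\,\Psi(t)\rangle-\langle D(t),(L-\tau^2)\Psi(t)\rangle=O(\eps^{-2}\tau).
\]
That is, $\langle D(t),\Psi(t)\rangle=O(\eps)$.

Since $vt>2/k$, the function $\Psi(t)$ is supported in $s>1/k$, whereas $\Psi(-t)$ and $f$ are supported in $s<0$. It follows that
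\begin{equation}\label{pair}
\langle\cos(t\sqrt L)f,\Psi(t)\rangle=\tfrac12+O(\eps).
\end{equation}

The functions $|f|$ and $|\Psi(t)|$ are products of $L^2$-normalized bump functions in the separate variables. Their widths agree in $s$, $u$ and $z$, and they differ by the factor \eqref{ratio} in each of the $n$ variables $y_i$. Hence
\[
\|f\|_p\,\|\Psi(t)\|_{p'}\sim\eps^{n(N+1)\sigma(p)}.
\]
On the support of $f$ the fields $Y_i$ and $Z_i$ vanish. Each application of $\partial_s$, $\partial_z$, $z^q\partial_u$ or $z^{q+1}\partial_{y_i}$ to $f$ costs at most a factor $O(\eps^{-3})$. So $\|L^lf\|_p\le C_l\,\eps^{-6l}\|f\|_p$ for all $l$. Lemma \ref{semi}(b) with $\lambda=\eps^{-3}$, together with \eqref{pair}, now gives
\[
1\lesssim\eps^{-3\alpha}\,\eps^{n(N+1)\sigma(p)}.
\]
Letting $\eps\to0$ we obtain \eqref{goal}. This completes the proof of Theorem \ref{T3}.\qed

\end{document}
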